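# Breaking the factor 2 for restricted assignment in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $\varepsilon>0$ we give a deterministic polynomial-time $(11/6+\varepsilon)$-approximation algorithm for makespan minimization under restricted assignment, with arbitrary job sizes. This is the first constant improvement in polynomial time on the factor 2 of Lenstra, Shmoys and Tardos. It proves a conjecture of Jansen and Rohwedder and matches, up to $\varepsilon$, the best known bound on the integrality gap of the configuration LP.

## 1. Introduction

In **Restricted Assignment**, each job $j$ has a size $p_j>0$ and a set $\Gamma(j)$ of allowed machines. Every job must be assigned to an allowed machine. The goal is to minimize the *makespan*, the largest total size on a machine.

A *configuration* of machine $i$ for target $T$ is a set of jobs allowed on $i$ with total size at most $T$. The *configuration LP* asks for a probability distribution over configurations for each machine, such that every job is covered with total probability at least 1. Let $\mathrm{OPT}^*\le \mathrm{OPT}$ be the least feasible target.

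### Previous results

Lenstra, Shmoys and Tardos [13] gave a 2-approximation, even for unrelated machines, and proved that beating $3/2$ is NP-hard. Shchepin and Vakhania [17] obtained $2-1/m$ for $m$ machines. Beating 2 by a constant is a well-known open problem, already for restricted assignment [16, 19].

Svensson [18] proved that the configuration LP has integrality gap at most $33/17$. Jansen and Rohwedder [11] improved this to $11/6$. Both proofs use local searches that are not known to run in polynomial time. In [11], Jansen and Rohwedder asked for a polynomial-time algorithm with the same guarantee, or at least with guarantee $2-\delta$, and conjectured that one exists. They later obtained $11/6+\varepsilon$ in time $n^{O(\varepsilon^{-1}\log n)}$ [12].

Polynomial-time ratios bounded away from 2 were known only in special cases. For two job sizes, work of Chakrabarty, Khanna and Li [7] and Annamalai [1] led to the ratio $7/4+\varepsilon$ of Bamas et al. [4]. For $|\Gamma(j)|\le2$, the ratio $7/4$ is known [8]. The general case is still listed as open in November 2026 [15].

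### The new result

**Theorem 1.** For every fixed $\varepsilon>0$ there is a deterministic polynomial-time algorithm that, given any instance of Restricted Assignment, finds a schedule of makespan at most $(11/6+\varepsilon)\,\mathrm{OPT}^*$.

### Approach and credit

As noted in [12], a main obstacle is posed by long chains in which one big job evicts another. Their links contribute no slack to the usual dual argument. The search can therefore involve many machines while offering very few ways to make progress.

We remove this obstacle before searching. We round the LP so that every big job is assigned in pieces of constant weight. The rounded solution is no longer LP-feasible, but it satisfies the inequalities that the search needs, with constant slack at every link of a chain. We then give a recursive search whose subproblems grow geometrically and are each solved only until a constant fraction of progress has been made.

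The search descends from Haxell's argument [10] and from [18]. From [11] we take stuck jobs, the values $\min\{p_j,5/6\}$, the rule for evicting big jobs, and the pairing of a deficit $1/6$ with a surplus $1/6$. Working in constant-fraction batches follows [1, 2]. Coarsening an LP solution was used for related problems in [7, 9]. Our rounding combines bit-by-bit rounding [14], the cutting of long alternating cycles [3], and the Beck–Fiala argument [6].

## 2. Certified instances

Fix $\varepsilon\le 1/100$ with $1/\varepsilon$ a multiple of 6, and put
$$L=\tfrac{11}{6}+10\varepsilon<2,\qquad L'=L-\varepsilon,\qquad z(p)=\min\{p,\tfrac56\}.$$

We use slightly more general instances. Each job is labelled *small*, with size at most $1/2$, or *big*, with size in $[1/2,1]$. A big job of size at least $5/6$ is *huge*. The size $p_{ij}$ of a huge job may depend on the machine, within $[5/6,1]$. Other sizes do not depend on the machine. Thus the *value* $z_j=z(p_{ij})$ never depends on the machine.

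A machine is *inert* if every big job allowed on it is allowed nowhere else.

**Definition.** An instance is **$(K,\eta)$-certified** if each big job is allowed on at most $K$ machines, each machine allows at most $K$ big jobs, and there are weights $y_{ij}\ge0$ (for big $j$ and $i\in\Gamma(j)$) and functions $D_i:[0,2]\to\mathbb R_{\ge0}$ as follows. Write $Y_i=\sum_j y_{ij}z_j$.

**(C1)** $\sum_i y_{ij}\ge1$ for every big job $j$, and $Y_i\le0.9$ for every machine $i$.

**(C2)** Let $F$ be a set of machines. Let $S_i$ be disjoint sets of small jobs with $i\in\Gamma(j)\subseteq F\cup\{i\}$ for $j\in S_i$, and with $p(S_i)\le2$ for $i\notin F$. Then
$$\sum_{i\in F}\bigl(p(S_i)+Y_i\bigr)+\sum_{i\notin F}D_i\bigl(p(S_i)\bigr)\le(1+2\varepsilon)|F|.$$

**(C3)** Let $i$ be a non-inert machine and $s\in[0,2]$. Let $b$ be a big job allowed on $i$, or the symbol $\bot$, which has size and value 0. Call a big job $j$ allowed on $i$ *blocked* if $s+p_{ib}+p_{ij}>L'$. If some job is blocked, then
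$$\sum_{j:\ j\text{ blocked or }z_j\le z_b}y_{ij}z_j\ \le\ z_b+D_i(s)-\eta .$$

Informally, $D_i(s)$ is the volume that the fractional big jobs on $i$ displace from any set of small jobs of volume $s$. The essential feature is the constant slack $\eta$ in (C3).

**Proposition 2.** From a solution of the configuration LP with target 1, one can construct in polynomial time a $(K,\eta)$-certified instance, where $K$ and $\eta>0$ depend only on $\varepsilon$. Any schedule of makespan at most $L$ for it yields, in polynomial time, a schedule of makespan at most $L+3\varepsilon$ for the original instance.

**Proposition 3.** For fixed $\varepsilon,K,\eta$, every $(K,\eta)$-certified instance can be scheduled with makespan at most $L$ in polynomial time.

A configuration LP solution with polynomial support and target $T\le(1+\varepsilon)\mathrm{OPT}^*$ can be found in deterministic polynomial time [5, 18]. After scaling $T$ to 1, the two propositions give the ratio $(11/6+13\varepsilon)(1+\varepsilon)$. Rescaling $\varepsilon$ proves Theorem 1.

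## 3. Coarsening a fractional assignment

**Lemma 4** (Beck–Fiala). Let $V_1,\dots,V_n$ be nonempty finite lists of vectors of $\ell_1$-norm at most $\Delta$, with averages $\bar v_1,\dots,\bar v_n$. One can choose $v_k\in V_k$ in polynomial time so that $\|\sum_k(v_k-\bar v_k)\|_\infty\le2\Delta$.

*Proof.* Start with uniform weights on each list. Suppose $f>0$ weights are fractional. We vary only these, preserving the total weight of each list and every coordinate of the weighted sum in which the fractional vectors have total absolute value above $2\Delta$. There are at most $f/2$ equations of the first kind and fewer than $f/2$ of the second. So we can move until another weight becomes 0 or 1. Once a coordinate is no longer preserved, it changes by at most $2\Delta$. ∎

Now consider a fractional assignment of big jobs, with $\sum_i x_{ij}=1$ and $\sum_jx_{ij}\le1$. The jobs with $x_{ij}>0$ are partitioned into *classes* of machine $i$. For such a class $q$ write $x_q=\sum_{j\in q}x_{ij}$, and similarly $y_q$.

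Some classes are *soft*. Each soft class has a nonnegative vector $c_q$ with $\|c_q\|_1\le2$, and $\sum_{q\text{ soft}}x_qc_q\le\mathbf 1$ coordinatewise.

**Lemma 5.** For every sufficiently small power $\kappa$ of $1/2$, one can find in polynomial time weights $y_{ij}\ge0$, supported within the support of $x$, and *overflows* $e_q\in[0,y_q]$, all multiples of $\kappa$, such that:

1. $\sum_iy_{ij}=1$ for each job, $\sum_{q\text{ of }i}(y_q-e_q)\le1$ for each machine, and $e_q=0$ unless $q$ is soft.
2. $|y_q-x_q|\le3\kappa$ and $e_q\le3\kappa$ for every class.
3. $\bigl\|\sum_{q\text{ soft}}(y_q-x_q)c_q\bigr\|_\infty$ and $\bigl\|\sum_{q\text{ soft}}e_qc_q\bigr\|_\infty$ are $O(\sqrt\kappa)$, with an absolute constant.

*Proof.* Build a flow network in which jobs have supply 1, machines have demand 1, classes conserve flow, and a node $\star$ balances the total. The arcs are:

- $j\to q$, carrying $y_{ij}$;
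- a *main* arc $q\to i$, carrying $y_q-e_q$;
- an *overflow* arc $q\to\star$ for each soft $q$, carrying $e_q$;
- $\star\to i$, carrying the unused capacity of $i$.

Start with $y=x$ and $e=0$. Let $u_0$ be the largest power of $1/2$ that is at most $\kappa$ divided by the number of classes. By flow integrality, we can round every arc up or down to a multiple of $u_0$. This contributes at most $2\kappa$ to the errors in item 3.

For $u=u_0,2u_0,\dots,\kappa/2$, we turn multiples of $u$ into multiples of $2u$, adding $O(\sqrt u)$ to those errors. These errors sum to $O(\sqrt\kappa)$. In particular, we may assume inductively that $\sum_{q\text{ soft}} y_qc_q\le2\cdot\mathbf 1$.

On every arc whose flow is an odd multiple of $u$, designate $u$ units as a *token*. Each node meets an even number of tokens, so the tokens decompose into undirected simple cycles.

*Cutting the cycles.* Let $r=\lceil u^{-1/2}\rceil$. Along each cycle, group the main arcs of soft classes into consecutive blocks of exactly $r$, leaving fewer than $r$ over. Use Lemma 4 to choose one arc in each block. Every token arc carries at least $u$, so each coordinate of $\sum_{q\text{ chosen}}c_q$ is at most $2/(ru)+4$.

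Replace the token on each chosen arc $q\to i$ by tokens on $q\to\star$ and $\star\to i$, rerouting its flow. This leaves $y$ unchanged and raises each coordinate of $\sum e_qc_q$ by at most $2/r+4u=O(\sqrt u)$.

*Rounding.* Each cycle is now a closed walk of tokens. Split it at every visit to $\star$. Each resulting closed walk has at most $3r$ tokens on main arcs of soft classes and at most two on overflow arcs.

Pushing $u$ units around such a walk, in either direction, turns each of its tokens into $0$ or $2u$ units. The two directions change the pair $(\sum y_qc_q,\sum e_qc_q)$ by opposite vectors of $\ell_1$-norm at most $2u(3r+4)$. Lemma 4 chooses directions for all walks with total error $O(\sqrt u)$ in each coordinate. All flows are now nonnegative multiples of $2u$.

At most two tokens lie on arcs leaving a given class, so this stage changes each of $y_q$ and $e_q$ by at most $3u$. The total change is at most $u_0+3(\kappa-u_0)\le3\kappa$. An empty arc $j\to q$ never receives a token, so the support does not grow. ∎

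## 4. Proof of Proposition 2

Call a job big if its size exceeds $1/2$. Round big sizes down to multiples of $\varepsilon$, keeping the label "big". There are at most $1/\varepsilon$ big sizes. A machine of load at most $L$ holds at most three big jobs, so undoing this rounding costs at most $3\varepsilon$.

Let $C_i$ be the random configuration of machine $i$, and let $x_{ij}=\Pr[j\in C_i]$. Each configuration contains at most one big job. By removing excess coverage, we may assume $\sum_ix_{ij}=1$ for every job.

### 4.1 The weights

The class $q=(i,p)$ consists of the big jobs of size $p$ with $x_{ij}>0$. We consider only nonempty classes.

Put $\beta=\varepsilon^2/4$. Let $a_i$ be the largest $p$ with $x_{(i,p)}\ge\beta$, or $0$ if there is none. Declare $(i,p)$ **soft** if $a_i<5/6$ and $p>a_i$.

For a class $q=(i,p)$ and a small job $j$, define
$$d_q(j)=\Pr[\,j\notin C_i\mid C_i\text{ contains a big job of size }p\,].$$
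Then, for every small job $j$ and every set $S$ of small jobs,
$$\sum_{q\text{ of }i}x_qd_q(j)\le1-x_{ij},\qquad \sum_{j\in S}p_j\,d_{(i,p)}(j)\ge\bigl(p(S)+p-1\bigr)^+. \tag{1}$$

Let $H_i$ be the set of small jobs with $1/2<x_{ij}<1$. These sets are disjoint, and $p(H_i)\le2$. For a soft class $q$ of $i$, define a vector indexed by machines by $c_q(i)=0$ and
$$c_q(k)=\sum_{j\in H_i}p_j\,d_q(j)\,\frac{x_{kj}}{1-x_{ij}}\qquad(k\ne i).$$
It records where the small jobs displaced by $q$ go. We have $\|c_q\|_1\le2$. By (1), $\sum_{q\text{ soft}}x_qc_q(k)\le\sum_jp_jx_{kj}\le1$.

Apply Lemma 5, and restrict each big job to the machines with $y_{ij}>0$. Define
$$w_q=\begin{cases}y_q+e_q/\varepsilon&q\text{ soft},\\ x_q&\text{otherwise},\end{cases}\qquad D_i(s)=(1-\varepsilon)\sum_{p}w_{(i,p)}\,(s+p-1)^+ .$$
Thus overflow is paid for by displacing additional small jobs.

Put $\nu=6\kappa/\varepsilon^2$. Over the classes of any one machine, each of $\sum|y_q-x_q|$, $\sum e_q$ and $\sum|w_q-x_q|$ is at most $\nu$. Choose $\kappa$, depending only on $\varepsilon$, so small that
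$$\nu\le\varepsilon\beta/10,\qquad \Bigl\|\sum_{q\text{ soft}}(w_q-x_q)c_q\Bigr\|_\infty\le\varepsilon/2. \tag{2}$$
Every machine has total weight at most $1+\nu$. Hence $Y_i\le0.85$, and the degree bounds hold with $K=2/\kappa$.

### 4.2 Property (C2)

**Lemma 6.** There is a fractional assignment $x'$ of the small jobs to allowed machines such that, for every machine $i$ and every set $S$ of small jobs allowed on $i$ with $p(S)\le2$,
$$Y_i+\sum_{j\text{ small}}p_jx'_{ij}\le1+\varepsilon, \tag{3}$$
$$D_i\bigl(p(S)\bigr)\le\sum_{j\in S}p_j(1-x'_{ij}). \tag{4}$$

*Proof.* Let $\Delta_{ij}=\sum_{q\text{ of }i}(w_q-x_q)d_q(j)$. Then $|\Delta_{ij}|\le\nu$, and $\Delta_{ij}\ge-(1-x_{ij})$ by (1). For $j\in H_i$ set
$$x'_{ij}=x_{ij}-\Delta_{ij},\qquad x'_{kj}=x_{kj}\Bigl(1+\frac{\Delta_{ij}}{1-x_{ij}}\Bigr)\quad(k\ne i).$$
Leave all other small jobs unchanged. This is a fractional assignment, and each entry changes by at most $\nu$.

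The small load of machine $k$ grows by at most $2\nu+\sum_{q\text{ soft}}(w_q-x_q)c_q(k)$. Also, $Y_k$ exceeds its original fractional big load by at most $\nu$. So (2) gives (3).

For (4), by (1) it suffices to show that $(1-\varepsilon)\sum_{q\text{ of }i}w_qd_q(j)\le1-x'_{ij}$. The sum is at most $1-x_{ij}+\Delta_{ij}$.

- If $j\in H_i$, this bound equals $1-x'_{ij}$.
- If $x_{ij}=1$, every $d_q(j)$ in the sum is zero.
- If $x_{ij}\le1/2$, then $(1-\varepsilon)(1-x_{ij}+\nu)\le1-x_{ij}-\nu\le1-x'_{ij}$. ∎

In the setting of (C2), a job of $S_i$ has all of its $x'$-mass on $F$ if $i\in F$, and mass $1-x'_{ij}$ on $F$ otherwise. Summing (3) over $F$ and using (4) therefore gives (C2). This argument still works if the bound in (3) is weakened to $1+2\varepsilon$.

### 4.3 Property (C3)

Call a machine *pure* if all big jobs allowed on it are huge and their total weight is at least $1-\varepsilon$. Call it *ordinary* otherwise.

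**Lemma 7.** Every ordinary machine satisfies (C3) with $\varepsilon\kappa$ in place of $\eta$.

*Proof.* Fix $i,s,b$ such that some job is blocked. Write $a=a_i$, and index the classes of $i$ by size. Call a size $p$ blocked if $s+p_{ib}+p>L'$. Let $P$ be the set of sizes that are blocked or have $z(p)\le z_b$. With $h(p)=(1-\varepsilon)(s+p-1)^+\in[0,2]$, we must show that
$$E:=\sum_{p\in P}y_pz(p)-\sum_pw_ph(p)\ \le\ z_b-\varepsilon\kappa .$$
Note that $a$ and $z_b$ are multiples of $\varepsilon$.

*Case 1: $a<z_b$.* The non-soft classes have size at most $a\le z_b-\varepsilon$ and total weight at most 1. The soft classes have total weight at most $\beta/\varepsilon+\nu\le\varepsilon/2$. Hence $E\le Y_i\le z_b-\varepsilon/2$.

*Case 2: $z_b=5/6\le a$.* There are no soft classes, so the total weight is at most 1. Since $i$ is ordinary, either the total weight is below $1-\varepsilon$, or a job of value at most $5/6-\varepsilon$ has weight at least $\kappa$. Hence $E\le Y_i\le z_b-\varepsilon\kappa$.

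In the remaining cases, $z_b\le a$ and $z_b=p_{ib}<5/6$. Every blocked size $p$ has $h(p)\ge(1-\varepsilon)(5/6+9\varepsilon-z_b)\ge5/6+\varepsilon-z_b$. So
$$z(p)-h(p)\le z_b-\varepsilon\quad\text{and}\quad h(p)\ge\varepsilon\qquad\text{for blocked }p. \tag{5}$$

*Case 3: $a>0$, and $a$ is blocked or $a\notin P$.* Put $t(p)=z(p)\mathbf 1[p\in P]-h(p)$. Then $t(p)\le z_b$ for all $p$. Moreover $t(a)\le z_b-\varepsilon$:

- If $a$ is blocked, this is (5).
- If $a\notin P$ and $b\neq\bot$, then $t(a)\le0$ and $z_b\ge1/2$.
- If $a\notin P$ and $b=\bot$, then $s>5/6$ because some job is blocked. So $t(a)=-h(a)\le-(1-\varepsilon)/3$.

Since $w_p\ge y_p$ for soft classes and $w_p=x_p$ otherwise,
$$E\le\sum_py_pt(p)+2\nu\le(1+\nu)z_b-\varepsilon(\beta-\nu)+2\nu\le z_b-\varepsilon\beta/2\le z_b-\varepsilon\kappa.$$

*Case 4: $a=0$, or $a\in P$ is not blocked.* Then $a=z_b$. A non-soft class has size at most $a$, is not blocked, and contributes at most $y_pz_b$ to $E$. A soft class outside $P$ contributes at most 0. A soft class in $P$ has $z(p)>z_b$, so it is blocked. By (5), it contributes
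$$y_pz(p)-(y_p+e_p/\varepsilon)h(p)\le y_p(z_b-\varepsilon)-e_p\le(y_p-e_p)z_b-\varepsilon y_p .$$
Some blocked class has $y_p\ge\kappa$, and $\sum_p(y_p-e_p)\le1$. Hence $E\le z_b-\varepsilon\kappa$. ∎

### 4.4 Pure machines

A pure machine has $a_i\ge5/6$, so it has no overflow and its total weight is at most 1. Replace it by two machines:

- A *slot* allows only its huge jobs. They keep their weights and have size 1 there. Put $D(s)=2s$.
- An inert machine allows its small jobs and one new private job, of size 1 and weight 1. Put $D=0$.

A schedule of makespan at most $L$ puts at most one job on the slot, and that job can take the place of the private job. Inequality (4) still holds, and (3) holds on the new machines with bound $1+2\varepsilon$.

It remains to create slack on the slots. Consider the bipartite support graph between slots and jobs. Whenever a weight drops to zero, we disallow that pair.

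**Step 1.** While the graph has a cycle, alternately raise and lower weights around it until one becomes zero. This preserves all totals and leaves a forest whose weights are multiples of $\kappa$.

**Step 2.** While some slot has degree at most two, remove it as follows.

- If it has degree 0, delete it.
- If it has degree 1, assign its job to it permanently and delete both.
- If it has degree 2, delete it and merge its two jobs into one huge job. On every other machine, add their weights and use the smaller of the sizes allowed there. The merged job has total weight at least 1. Lower its weights in multiples of $\kappa$ until the total is 1.

To undo a merge, put the constituent that defined the size on the merged job's machine, and put the other constituent on the deleted slot.

These operations preserve the forest, the degree bounds and (3). They also preserve Lemma 7: if a merged job is blocked or has value at most $z_b$, the same holds for each constituent allowed on that machine, and no weight is added.

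**Step 3.** Every slot now has degree at least three. Root each tree that contains a slot at one of its slots. For every slot, designate a *first* and a *second* child job. A child has weight less than 1 on its parent, so it is also allowed on an ordinary machine or on a child slot.

From each slot start a path at its first child. From a job, move to an allowed ordinary machine and stop, if there is one. Otherwise move to a child slot and then to that slot's second child.

A first child lies only on the path starting at its parent. A second child lies only on paths through its grandparent. By induction on depth, every job lies on at most one path.

For every job on a path, shift weight $\xi=\varepsilon\kappa/(2K)$ from the preceding machine to the following one. Every slot loses exactly $\xi$ in total. Every ordinary machine gains at most $K\xi=\varepsilon\kappa/2$.

Now (C1) holds. So does (C2), because (3) holds everywhere with bound $1+2\varepsilon$. Take $\eta=\xi/2$. Ordinary machines satisfy (C3) by Lemma 7. A slot has $Y_i\le5/6-\eta$, which gives (C3) for $b\ne\bot$. If $b=\bot$ and some job is blocked, then $s>5/6$, so $D_i(s)>5/3$ and (C3) holds again. This proves Proposition 2. ∎

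## 5. Proof of Proposition 3

We may assume $\eta\le\varepsilon$. Put
$$\lambda=\eta/3,\qquad \mu=\lambda/2,\qquad \gamma=\varepsilon^2\mu^2/100,\qquad \theta=\varepsilon\gamma/100.$$
In this section, $O(1)$ denotes a constant depending on $\varepsilon,K,\eta$.

Insert the jobs one at a time. Put the new job on any allowed machine, called the *root*, and then reduce the root's load to at most $L$ by moves. A *move* takes one job to another allowed machine on which it *fits*, meaning that the resulting load is at most $L$.

Thus every non-root machine always has load at most $L$ and at most three big jobs. The root has at most four. Write $z(i)$ for the total value of the jobs currently on $i$.

### 5.1 Contexts

A **context** $(F,M)$ consists of a set $F$ of *frozen* machines containing the root, and a set $M$ of *marks*. A mark is a pair $(i,b)$ of a non-root machine and a big job allowed on it. The *size* of the context is $N=|F|+|M|$.

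- A mark $(i,b)$ is *live* if $b$ is on $i$, and *dead* otherwise.
- A big job $j$ is *banned* on $i$ if $i$ has at least two marks, or has a mark $(i,b)$ with $p_{ij}\le p_{ib}$. Dead marks count here.
- A move *respects* the context if its target is not frozen and its job is not banned there.
- A job is *active* if it is on a frozen machine or belongs to a live mark.
- A small job $j$ on $i$ is *$F$-stuck* if $\Gamma(j)\subseteq F\cup\{i\}$. Let $s_i(F)$ be the total size of these jobs.

Under moves that respect the context, no job becomes active, and an active job becomes inactive when it moves. Stuck jobs never move, so $s_i(F)$ never decreases. It is also monotone in $F$.

The *surplus* of the context is
$$Q=\sum_{i\in F}\bigl(z(i)-1-3\varepsilon\bigr)+\lambda\cdot\#\{\text{live marks}\}-\#\{\text{dead marks}\}.$$
The context is **valid** if the following hold.

**(V1)** $Q\ge\mu N$.

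**(V2)** Inert machines have no marks. If $i$ has exactly one mark $(i,b)$, then some big job $j$ allowed on $i$ satisfies $s_i(F)+p_{ib}+p_{ij}>L'$.

We define a recursive procedure $\mathrm{Improve}(F,M)$, which is called on a valid context and makes only moves respecting it. Its *progress* is the total size of its active jobs that have moved, measured on the machines they left. This includes moves made by recursive calls.

**A call returns at the moment its progress reaches $\theta N$.** Any deeper calls then running are abandoned. All moves are kept.

Moving an active job of size $p$ lowers $Q$ by at most $4p$, since a marked job has $p\ge1/2$. So while a call is running, (V2) persists and
$$Q\ge(\mu-4\theta)N. \tag{6}$$

If the root has load above $L$, its value exceeds $\frac56\cdot\frac{11}6>\frac32$, so $(\{\text{root}\},\emptyset)$ is valid. At most $\lceil1/\theta\rceil$ calls on this context bring the load down to $L$. It remains to define Improve and show that it returns in polynomial time.

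### 5.2 The procedure

A *ticket* is a planned move of a small job. An *order* is a planned move of a big job. The *inflow* of a machine is the total size of all tickets issued to it in the current phase. These objects are local to one call.

**Phase 1: small jobs on frozen machines.** While some small job on $F$ has no ticket and has an allowed machine outside $F$ with inflow below $\varepsilon$, issue a ticket to that machine.

If the tickets have total size at least $\gamma N$, go to **Serve**. Otherwise let $Z$ be the set of machines with inflow at least $\varepsilon$, discard the tickets, and go to Phase 2.

**Phase 2: big jobs.** A *request* is a pair $(j,i)$ such that $j$ is an active big job without an order, $i\in\Gamma(j)\setminus(F\cup Z)$, and $j$ is neither on $i$ nor banned on $i$. Here "active" and "banned" always refer to $(F,M)$.

Write $s_i=s_i(F\cup Z)$, and let $B_i$ be the total size of the big jobs on $i$. Repeat the following *round*. The set $Z$, the orders and the tickets persist between rounds.

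**(a)** While some request satisfies $s_i+B_i+p_{ij}\le L'$:

- Make it an order.
- Give each small job on $i$ that is not $(F\cup Z)$-stuck a ticket to an allowed machine outside $F\cup Z\cup\{i\}$. These tickets belong to the order.
- Then add to $Z$ the machine $i$ and all machines with inflow at least $\varepsilon^2$.
- If at least $\gamma N$ orders have now been made, go to **Serve**.

**(b)** Classify every remaining request $(j,i)$.

- It has *type 0* if $s_i+p_{ij}>L'$. It selects nothing.
- Otherwise $i$ holds a big job, by (a). Let $b$ be the smallest, with ties broken by a fixed order. The request has *type 1* if $s_i+p_{ib}+p_{ij}>L'$. It selects $b$.
- Otherwise it has *type 2*. It selects all big jobs on $i$, of which there are at least two by (a).

Let $M'$ be $M$ together with the marks $(i,b)$ for all selected jobs. Call $\mathrm{Improve}(F\cup Z,M')$. The set $M'$ is formed afresh from $M$ in each round.

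**Serve.** An order is *open* if its job has not moved since the order was made. A ticket is *open* if its job has not moved since it was issued and its order, if it has one, is open. Let $O$ be the set of target machines of open orders. Let $W$ be the set of targets of open tickets that lie outside $O$. Repeat the following.

1. As long as possible, execute an open order whose job fits, or an open ticket into $W$ whose job fits, updating $O$ and $W$.
2. Call $\mathrm{Improve}(F\cup O\cup W,\ M)$.

All moves made in Serve respect $(F,M)$. Every recursive context contains $F$ and $M$, so all deeper moves respect $(F,M)$ too.

### 5.3 Every recursive context is valid and larger

Whenever step (b) is reached, fewer than $\gamma N$ orders have been made, each with tickets of total size at most 2. Hence
$$|Z|\le\frac{\gamma N}{\varepsilon}+\gamma N\Bigl(1+\frac2{\varepsilon^2}\Bigr)\le\frac{\mu^2N}{25}. \tag{7}$$
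Also, by Phase 1, the small jobs on $F$ that are not $(F\cup Z)$-stuck have total size less than $\gamma N$.

The next lemma is the only place where (C1)–(C3) are used.

**Lemma 8.** In step (b), $|M'\setminus M|\ge\mu N/2$.

*Proof.* Put $F'=F\cup Z$, and let $A$ be the set of active big jobs without an order. For $i\notin F'$, let $\ell_i$ be the number of live marks of $M$ on $i$, and let $v_i$ be the total value of their jobs. Let $n_i$ be the number of marks on $i$ that are dead or belong to $M'\setminus M$. We claim that
$$\sum_{j\in A}y_{ij}z_j\le v_i-\lambda\ell_i+D_i(s_i)+n_i\qquad(i\notin F'). \tag{8}$$

If $n_i\ge1$ or $\ell_i\ge2$, the right side is at least $0.9$, and (C1) applies.

Otherwise $i$ has at most one mark, and any such mark is live. Let $b$ be its job, or $\bot$ if there is no mark. Consider a job $j\in A$ allowed on $i$.

- If $j$ is on $i$, then $j=b$.
- If $j$ is banned on $i$, then $z_j\le z_b$.
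- Otherwise $(j,i)$ is a request. It creates no new mark, so it has type 0, or it has type 1 and selects $b$. Either way, $j$ is blocked in the sense of (C3), with $s=s_i$.

If $b\ne\bot$, then (V2) supplies the hypotheses of (C3), which gives (8). If $b=\bot$, either the sum in (8) is empty or there is a request $(j,i)$. In the latter case $i$ is not inert and $j$ is blocked, so (C3) again applies. This proves (8).

By (C1) and (8),
$$\sum_{j\in A}z_j\le\sum_{i\in F'}Y_i+\sum_{i\notin F'}\bigl(v_i-\lambda\ell_i+D_i(s_i)+n_i\bigr).$$
Fewer than $\gamma N$ jobs have orders, and the non-stuck small jobs on $F$ have total size less than $\gamma N$. Therefore
$$\sum_{j\in A}z_j+\sum_{i\in F'}s_i\ \ge\ \sum_{i\in F}z(i)+\sum_{i\notin F'}v_i-2\gamma N .$$
Combine these two inequalities with (C2), applied to $F'$ and the sets of $F'$-stuck jobs. This gives
$$\sum_{i\in F}z(i)+\lambda\sum_{i\notin F'}\ell_i\le(1+2\varepsilon)|F'|+2\gamma N+\sum_{i\notin F'}n_i .$$
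At most $3|F'|$ live marks lie on $F'$, and $3\lambda\le\varepsilon$. It follows that
$$Q\le2|Z|+2\gamma N+|M'\setminus M|.$$
Now (6) and (7) give the lemma. ∎

**Lemma 9.** Every recursive call is made on a valid context of size $N'\ge(1+\gamma/2)N$.

*Proof.* Let $Q'$ be the surplus of the new context.

*Calls from Phase 2.* The size bound follows from Lemma 8. Each machine of $Z$ lowers the surplus by at most 2, and each new mark raises it by $\lambda=2\mu$. Thus
$$Q'-\mu N'\ge-4\theta N-3|Z|+\mu|M'\setminus M|\ge0 .$$
Property (V2) holds because inert machines receive no requests, and a new mark that is alone on its machine comes from a request of type 1.

*Calls from Serve.* Property (V2) is inherited. If Serve was entered from Phase 1, the open tickets have total size at least $(\gamma-\theta)N$, and each inflow is below 1. If it was entered from Phase 2, at least $(\gamma-2\theta)N$ orders are open, and they have distinct targets. In both cases $|O|+|W|\ge\gamma N/2$, which is the size bound.

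We next show that
$$|O|\le(1+3\varepsilon)|W|. \tag{9}$$
This is trivial if there are no orders. The target of an open order has received no job since the order was made. Its job does not fit, so its open tickets have total size more than $L-L'=\varepsilon$.

Call a ticket *closing* if it belongs to the order at which the inflow of the ticket's target reached $\varepsilon^2$. A machine receives closing tickets from at most one order, and its other tickets have total size below $\varepsilon^2$. The target of an order receives no closing tickets: it was outside $Z$ when the order was made, and it receives no tickets afterwards.

So at most $|W|$ open orders have an open closing ticket. Every other open order has open non-closing tickets of total size more than $\varepsilon$, while all such tickets together have size at most $\varepsilon^2(|O|+|W|)$. Hence $|O|\le|W|+\varepsilon(|O|+|W|)$, which gives (9).

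A machine of $O$ has load above $L-1$, so its value is at least $5/6$. A machine of $W$ has load above $L-1/2$. If it holds at most one huge job, its value is at least its load minus $1/6$. Otherwise its value is at least $5/3$. In both cases its value is at least $7/6+10\varepsilon$. By (9),
$$Q'-Q\ge\bigl(\tfrac16+7\varepsilon\bigr)|W|-\bigl(\tfrac16+3\varepsilon\bigr)|O|\ge3\varepsilon|W|\ge\varepsilon(|O|+|W|).$$
Therefore $Q'-\mu N'\ge-4\theta N+(\varepsilon-\mu)\gamma N/2\ge0$. ∎

### 5.4 Running time

**Lemma 10.** For each $k\ge0$, a call of size $N$ makes $O(1)$ direct recursive calls with size in $[2^kN,2^{k+1}N)$.

*Proof.* At most one child call ends because the parent returns or is abandoned. Any other child, of size $N'$, makes progress at least $\theta N'$, while the parent's progress stays below $\theta N$. So we have:

$(*)$ The child moves jobs of total size at least $\theta(N'-N)$ that are active for it but not for the parent.

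*Phase 2.* By $(*)$ and Lemma 8, in each completed round, jobs of total size at least $\theta\mu N/2$ move that were on $Z$ or were selected. It suffices to bound the total size of such jobs, over all rounds, by $O(N)$.

Machines of $Z$ receive no jobs during this phase, so they account for at most $2|Z|\le N$.

Initially there are at most $4KN$ requests, and no new request ever appears. Fix a request $(j,i)$. Since $s_i$ never decreases, we have the following.

- Once it has type 0, it keeps type 0.
- During a round in which it has type 1, only big jobs larger than the selected one can enter $i$. So its type never becomes 2 afterwards. In the fixed order by size, its selected job never goes back, and it advances whenever that job leaves. This happens at most $K$ times.
- During a round in which it has type 2, no big job can enter $i$. As $i$ holds at most three big jobs, a selected job leaves in at most two such rounds.

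So each request accounts for total size at most $2(K+2)$. Phase 2 therefore has $O(1)$ rounds.

*Serve.* The set $O\cup W$ only shrinks. Write $\omega=|O\cup W|$ and
$$\Phi=|O|+\sum_{i\in O\cup W}\bigl(1+\text{load of }i+\text{total size of open tickets to }i\bigr).$$
Every inflow is below 3, so $\omega\le\Phi\le7\omega$. Executing an order or a ticket does not increase $\Phi$.

A child call has size $N+\omega$ and moves nothing onto $O\cup W$. By $(*)$, it lowers $\Phi$ by at least $\theta\omega\ge\theta\Phi/7$. So only $O(1)$ calls are made while $\omega$ stays within a given factor of 2. Since $\omega\ge\gamma N/2$ at every call, the lemma follows. ∎

Every context has size at most $N_{\max}=(K+1)m$, where $m$ is the number of machines. Let $R$ be the constant in Lemma 10, and choose a constant $\alpha$ with
$$R\Bigl((1+\gamma/2)^{-\alpha}+\sum_{k\ge1}2^{-k\alpha}\Bigr)\le\frac12 .$$
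By Lemmas 9 and 10, the children of a call of size $N$ satisfy $\sum (N')^{-\alpha}\le\frac12N^{-\alpha}$. Downward induction on $N$ shows that the call generates at most $2(N_{\max}/N)^\alpha$ calls in total, including itself.

The work between consecutive recursive calls is polynomial. Until it returns, the procedure always goes on to make another recursive call. Hence the outermost call returns, with its required progress, in polynomial time. This proves Proposition 3, and with it Theorem 1. ∎

## 6. Concluding remarks

The exponent $\alpha$ is polynomial in $1/\varepsilon$, and we have not tried to make the algorithm practical. A ratio below $11/6$ relative to $\mathrm{OPT}^*$ would require a better bound on the integrality gap. The theorem does not cover general unrelated machines, where beating 2 remains open.
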